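\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\pp}{\partial}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\ua}{u^{ap}}
\newcommand{\tu}{\tilde u}
\newcommand{\teta}{\tilde\eta}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calY}{{\mathcal Y}}
\newcommand{\en}{{\mathfrak e}}
\newcommand{\dive}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
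\newtheorem{lemma}{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Adiabatic blow-up for the real defocusing wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing wave equation $\pp_t^2u-\Delta u+u^p=0$ has
\emph{real-valued} solutions that blow up in finite time from smooth, compactly
supported data, in every space dimension $d\ge4$ and for every odd $p\ge 29$, as
well as for some smaller powers. Blow-up had been established for systems and for
complex-valued solutions. Our solutions are slow modulations of the periodic orbits
of $U''+U^p=0$, and the modulation is governed by an imploding solution of the
relativistic Euler equations. Real orbits are subject to parametric resonance, which
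obstructs energy estimates in time. We replace these by an estimate in the radial
direction, based on an exact identity for the zero mode.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the defocusing nonlinear wave equation
\beq\label{NLW}
\pp_t^2u-\Delta u+u^p=0,
\eeq
where $p\ge3$ is an odd integer and the unknown is a real-valued function on a subset
of $\R^{1+d}$, $d\ge3$. The equation conserves the positive energy
\[
\int_{\R^d}\frac12(\pp_tu)^2+\frac12|\nabla u|^2+\frac{u^{p+1}}{p+1}\,dx .
\]
When $p\le\frac{d+2}{d-2}$, smooth compactly supported data give rise to global smooth
solutions, by work of J\"orgens \cite{Jorgens}, Struwe \cite{Struwe}, Grillakis
\cite{Grillakis} and Shatah and Struwe \cite{ShatahStruwe}. It is a long-standing
problem to decide whether this remains true in the \emph{energy-supercritical} case
$p>\frac{d+2}{d-2}$. The known large-data regularity theorems, such as
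\cite{KenigMerle,KillipVisan}, assume a bound on a scale-invariant norm.

Singular solutions have been found when the unknown has more than one component. Tao
\cite{Tao} constructed them for a system in $d=3$ with a specially designed defocusing
potential. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} discovered that smooth
implosions of a compressible fluid generate blow-up for the defocusing Schr\"odinger
equation. Shao, Wei and Zhang \cite{SWZ1,SWZ2} carried this mechanism over to
\emph{complex-valued} solutions of $\pp_t^2u-\Delta u+|u|^{p-1}u=0$, for $d=4$, $p\ge29$
and for $d\ge5$, $p\ge17$, and Buckmaster and Chen \cite{BC} added the case $d=4$, $p=7$.
The complex solutions have the form $|u|e^{i\theta}$ with a rapidly rotating phase and a
slowly varying, positive modulus. Their construction rests on the symmetry
$u\mapsto e^{ia}u$, which has no counterpart for real $u$.

Our main result shows that global regularity also fails for the scalar equation. We
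are not aware of an earlier example of this, for any $d$ and $p$.

\begin{theorem}\label{thm:1}
Let $p$ be odd, and assume that
\[
d\ge4\mbox{ and }p\ge29,\qquad\mbox{or}\qquad d\ge5\mbox{ and }p\ge17,
\qquad\mbox{or}\qquad d\ge4\mbox{ and }p=7 .
\]
Then there exist $u_0,u_1\in C^\infty_c(\R^d;\R)$ such that the smooth solution of
\eqref{NLW} with $(u,\pp_tu)|_{t=0}=(u_0,u_1)$ has a finite maximal time of existence $T$,
and $\limsup_{t\nearrow T}\|u(t)\|_{L^\infty}=\infty$.
\end{theorem}

We approach the problem through the adiabatic approximation, in the form developed by
Geevechi and Jerrard \cite{GJ} for Abelian Higgs models. They begin with a moduli space
of solutions that depend on fewer variables, let the moduli vary slowly according to a
wave map equation, and show that the result can be corrected to a true solution. In our
setting the moduli space consists of the periodic orbits of an oscillator. We set
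\beq\label{constants}
\sigma:=\frac2{p-1},\qquad \ell:=1+2\sigma,\qquad \nu:=\frac2{p+1},
\eeq
and we let $U$ be the periodic function determined by
\beq\label{U.def}
U''+U^p=0,\qquad U(0)=0,\quad U'(0)=1 .
\eeq
If $\theta$ is an affine function on $\R^{1+d}$ with timelike gradient, then
\beq\label{ansatz}
u=\omega^\sigma U(\theta),\qquad \omega:=\big((\pp_t\theta)^2-|\nabla\theta|^2\big)^{1/2},
\eeq
solves \eqref{NLW}. According to the formal modulation theory of Whitham \cite{Whitham}
and Luke \cite{Luke}, see also Lebeau \cite{Lebeau}, \eqref{ansatz} is still an
approximate solution when the gradient of $\theta$ varies slowly, provided that
\beq\label{whitham}
\pp_t(\omega^{2\sigma}\pp_t\theta)-\nabla\cdot(\omega^{2\sigma}\nabla\theta)=0 .
\eeq
This is the equation of an irrotational relativistic fluid with sound speed
$\ell^{-1/2}$, and it is the same equation that arises in the complex case. If $\theta$ is
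radial and homogeneous of degree $1-\beta$ in $\{t<0\}$, then $v=\pp_r\theta/\pp_t\theta$
is a function of $Z=r/|t|$, and \eqref{whitham} reduces to
\beq\label{ODE}
Z\big[(1-Zv)^2-\ell(Z-v)^2\big]v'
=(1-v^2)\big[\beta\ell(1-v^2)Z-(d-1)v(1-Zv)\big].
\eeq

\begin{definition}\label{def:profile}
An \emph{imploding profile} for $(d,p)$ is a number $\beta>1$ together with a smooth odd
solution $v:[-Z_0,Z_0]\to(-1,1)$ of \eqref{ODE}, for some $Z_0>1$.
\end{definition}

The following known result about \eqref{ODE} is the only fact that we use beyond
textbook material.

\begin{thmA}
An imploding profile exists if $d=4$ and $p\ge29$ is odd, or if $d=5$ and $p\ge17$ is odd
\emph{(Shao, Wei and Zhang \cite{SWZ1,SWZ2})}. It also exists if $d=4$ and $p=7$
\emph{(Buckmaster and Chen \cite{BC})}.
\end{thmA}

In those papers the profile is constructed for all $Z\ge0$. The proof in \cite{BC} is
computer-assisted, and we need it only for the case $p=7$ of Theorem \ref{thm:1}.

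The inequality $\beta>1$ says that the frequency $\omega\approx|t|^{-\beta}$ is much larger
than the rate $|t|^{-1}$ at which it changes. The adiabatic parameter is therefore
$|t|^{\beta-1}$, and it tends to zero at the singularity. We will deduce Theorem
\ref{thm:1} from the following statement, which lifts every imploding profile to a real
solution.

\begin{theorem}\label{thm:2}
Let $d\ge3$, let $p\ge3$ be odd, and let $(\beta,v)$ be an imploding profile. Set
$b:=\beta-1$, and let $\theta_0$ be the corresponding solution of \eqref{whitham}, defined
in \eqref{theta0.def}, with frequency $\omega_0$. Then there exist $Z_*>1$, $\tau_*>0$ and a
smooth, radial, real-valued solution $u$ of \eqref{NLW} in
\[
\{(t,x):-\tau_*<t<0,\ |x|<Z_*|t|\}
\]
such that
\beq\label{t2.estimate}
u=\omega_0^\sigma\big(U(\theta_0)+O(|t|^{b/2})\big)
\eeq
uniformly in this set. In particular,
$u(t,0)=|t|^{-\beta\sigma}\big(U(|t|^{-b}/b)+O(|t|^{b/2})\big)$.
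\end{theorem}

\begin{remark}
The solution changes sign infinitely often as $t\nearrow0$, and its amplitude exceeds
the scale-invariant rate $|t|^{-\sigma}$. We describe it only in a neighborhood of the
backward light cone of the origin, and we make no claim about its stability.
\end{remark}

\begin{remark}\label{rmk:d3}
The proof of Lemma \ref{lem:phase} shows that an imploding profile can exist only if
$\beta(\ell+\sqrt\ell)<d-1$. This excludes $d=3$, about which our results say nothing.
For $d\ge4$, the restrictions on $p$ in Theorem \ref{thm:1} come only from Theorem A.
\end{remark}

\subsection{Notation}

We write $\Box=\pp_t^2-\Delta$ and
\[
\langle\pp f,\pp g\rangle=\pp_tf\,\pp_tg-\nabla f\cdot\nabla g,\qquad
\dive(f\pp g)=\pp_t(f\pp_tg)-\nabla\cdot(f\nabla g).
\]
For $t<0$ we use the variables
\[
\tau=-t,\qquad s=-\log\tau,\qquad r=|x|,\qquad Z=r/\tau ,
\]
so that $\tau\pp_t=\pp_s+Z\pp_Z$ and $\tau\pp_r=\pp_Z$. We always assume $\tau<1$. Smooth
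radial functions are identified with smooth even functions of $r$, or of $Z$. Variables used
as subscripts denote partial derivatives. We set
\[
\calC(Z_1,\tau_1):=\{(t,x):0<\tau<\tau_1,\ |x|<Z_1\tau\}.
\]

We let $\calB$ be the algebra of smooth functions of $(s,Z)$, defined for $|Z|\le Z_0$ and
large $s$, that are bounded together with all their derivatives. We use the same symbol
when there is an additional periodic variable $\vartheta$. A function is \emph{flat} if it
and all its derivatives are $O(\tau^j)$ for every $j$. For nonnegative quantities, $f\approx g$
means that $C^{-1}g\le f\le Cg$. Constants may always depend on $d$, $p$ and the profile.

\subsection{outline of the paper, and ideas of the proof}

Following \cite{GJ}, which in turn builds on \cite{dPJM}, we look for a solution
$u=\ua+\tu$, where $\ua$ is given by an asymptotic expansion and $\tu$ by a contraction
argument. Section \ref{sec:background} collects the facts we need about $U$ and $\theta_0$.
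In Section \ref{sec:construction} we construct $\ua$, with a flat error. As in \cite{GJ},
each step of the expansion removes the component of the error along the zero mode $U'$
by solving a linearized modulation equation, and removes the rest by inverting the
linearized operator in the fast variable.

The main issue is to solve
\[
L\tu=f,\qquad L:=\Box+p(\ua)^{p-1},
\]
while losing only a power of $\tau$. If we freeze the slow variables and take a Fourier
transform in space, we are led to Hill's equation
\[
\phi_{\theta\theta}+\big(pU^{p-1}(\theta)+|\xi|^2\big)\phi=0 .
\]
Its solutions grow exponentially when $|\xi|^2$ lies in a spectral gap. This parametric
resonance is well known, see \cite{Lebeau,GKLS}. Since $\theta\approx\tau^{-b}$, one must
expect the Cauchy problem for $L$ to amplify errors by a factor such as $\exp(C\tau^{-b})$,
in either direction of time. A flat error is not small enough to compensate for this.

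We therefore do not solve a Cauchy problem. By the duality argument familiar from local
solvability \cite{Hormander}, it is enough to estimate functions that have compact support
in both space and time. In Section \ref{sec:comoving} we introduce coordinates
$(\theta,\rho)$ in which the large, oscillating potential depends on $\theta$ alone. It then
drops out of a radial multiplier identity in the spirit of Morawetz \cite{Morawetz}.

What remains is the difficulty met in \cite[Section 5.2]{GJ}. The basic identity controls
the zero mode poorly, and some of its error terms are too large by one power of the
adiabatic parameter. The remedy found in \cite{GJ} is to write the equation of the zero mode
separately, and to use its exact structure to express the large terms as derivatives. We do
this by means of Lemma \ref{lem:identity} below. The outcome, in Section \ref{sec:linests}, is a
sideways energy estimate, of a type used for one-dimensional wave equations in control
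theory \cite{Zuazua}, which holds at all frequencies, resonant or not.

Theorems \ref{thm:1} and \ref{thm:2} are proved in Section \ref{sec:mainproofs}. The
linearized modulation equation is solved in an appendix.

\subsection{An algebraic lemma}

Conservation of energy for \eqref{U.def} reads
\beq\label{U.energy}
(U')^2+\nu U^{p+1}=1 .
\eeq
In the next lemma, $c$ is the coefficient of the zero mode $U'$ in a perturbation $\phi$ of
$U$, and $E$ is the first variation of the energy of the oscillator.

\begin{lemma}\label{lem:identity}
For a smooth function $\phi$ of one variable, let
\[
H\phi:=\phi''+pU^{p-1}\phi,\qquad c:=U'\phi-\nu U\phi',\qquad E:=U'\phi'-U''\phi .
\]
Then
\beq\label{id1}
U'c=\phi-\nu UE,\qquad\qquad U'\phi'=E+U''\phi,
\eeq
and
\beq\label{id2}
(cE)'=(1-\nu)E^2+(\phi-2\nu UE)H\phi .
\eeq
\end{lemma}

\begin{proof}
We have $U'c+\nu UE=((U')^2-\nu UU'')\phi=\phi$ by \eqref{U.energy}, and \eqref{id1}
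follows. Since $HU'=0$, we have $E'=U'H\phi$. Since $\nu p-1=1-\nu$,
\[
c'=(1-\nu)U'\phi'+(\nu p-1)U^p\phi-\nu UH\phi=(1-\nu)E-\nu UH\phi .
\]
Thus $(cE)'=(1-\nu)E^2+(U'c-\nu UE)H\phi$, which is \eqref{id2}.
\end{proof}

\section{the oscillator and the imploding phase}\label{sec:background}

\subsection{the moduli space and its zero mode}

The nonzero solutions of $u''+u^p=0$ are the functions $\omega^\sigma U(\omega t+a)$ with
$\omega>0$ and $a\in\R$. Differentiating with respect to the two moduli, we find that $U'$
and $\sigma U+\vartheta U'$ span the solutions of $H\phi=0$, where $\vartheta$ is the
independent variable. The second of these is unbounded. From now on, \emph{periodic} means
periodic with the period of $U$. On periodic functions $H$ is self-adjoint and elliptic,
with kernel spanned by $U'$. The Fredholm alternative gives

\begin{lemma}\label{lem:fredholm}
For every smooth periodic $g$ there are a unique $a\in\R$ and a unique smooth periodic $w$,
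orthogonal to $U'$, such that $Hw+aU'=g$. If $g$ is orthogonal to $U'$, then $a=0$. The map
$g\mapsto(a,w)$ is linear and continuous in $C^\infty$, and hence preserves smooth dependence
on parameters.
\end{lemma}

\subsection{the imploding phase}

We fix an imploding profile. Since $|v|<1$, we may decrease $Z_0>1$ so that $Zv<1$ on
$[-Z_0,Z_0]$. We define
\beq\label{theta0.def}
P(Z):=\exp\int_0^Z\frac{\beta v(y)+yv'(y)}{1-yv(y)}\,dy,\qquad
\theta_0:=\frac{\tau^{-b}}{b}\,P\,(1-Zv).
\eeq
Both are smooth, positive and even in $Z$.

\begin{lemma}\label{lem:phase}\quad

{\bf 1}. We have $\pp_t\theta_0=\tau^{-\beta}P$ and $\pp_r\theta_0=\tau^{-\beta}Pv$, so that
$\omega_0=\tau^{-\beta}P\sqrt{1-v^2}$. Moreover, $\theta_0$ solves \eqref{whitham}.

{\bf 2}. There exists $c_0>0$ such that $Z-v\ge2c_0Z$ on $[0,Z_0]$.

{\bf 3}. The function $D:=(1-Zv)^2-\ell(Z-v)^2$ has exactly one zero $Z_{\rm s}$ in $[0,Z_0]$.
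This zero is simple and lies in $(0,1)$.
\end{lemma}

\begin{proof}
The definition of $P$ gives $(P(1-Zv))'=bPv$, and the formulas for the derivatives of
$\theta_0$ follow. With $Q:=P^\ell(1-v^2)^\sigma$ we have
$\omega_0^{2\sigma}\pp_t\theta_0=\tau^{-\beta\ell}Q$, and \eqref{whitham} becomes
\beq\label{mass}
\big(Z^{d-1}Q\,(Z-v)\big)'=(d-\beta\ell)Z^{d-1}Q .
\eeq
After division by $Z^{d-1}Q$, this states that
\[
(Z-v)\Big(\ell\,\frac{\beta v+Zv'}{1-Zv}-(\ell-1)\frac{vv'}{1-v^2}\Big)
=v'+(d-1)\frac vZ-\beta\ell .
\]
Multiplying by $Z(1-Zv)(1-v^2)$ and collecting the terms that contain $v'$, we obtain exactly
\eqref{ODE}. This proves {\bf 1}.

We integrate \eqref{mass} from $0$ to $Z$. Taking $Z=1$ shows that $d>\beta\ell$, because
$v(1)<1$. Then {\bf 2} follows, since $Q$ is bounded above and below.

Next, $D(0)=1$ and $D(1)=(1-\ell)(1-v(1))^2<0$, so $D$ has a zero in $(0,1)$. By {\bf 2}, on
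$[0,Z_0]$ the function $D$ is the product of a positive function and
\[
D_-:=1+\sqrt\ell\,v-Z(v+\sqrt\ell).
\]
Let $D_1$ be the expression in square brackets on the right-hand side of \eqref{ODE}. Then
\beq\label{sonic}
(v+\sqrt\ell)D_1+\big(\beta\ell(1-v^2)+(d-1)v^2\big)D_-
=\sqrt\ell\,(1-v^2)\big(\beta\sqrt\ell-(d-1-\beta\ell)v\big).
\eeq
By \eqref{ODE}, $D_1$ vanishes at any zero of $D_-$, to at least the same order. At such a
point $(d-1-\beta\ell)v=\beta\sqrt\ell$. This determines $v$, and then $D_-=0$ determines $Z$.
If the zero were not simple, then \eqref{sonic} would give $v'=0$ there, and hence
$D_-'=-(v+\sqrt\ell)\ne0$, a contradiction. This proves {\bf 3}.

Finally, $D_1(Z_{\rm s})=0$ forces $0<v(Z_{\rm s})<1$, which gives the inequality in Remark
\ref{rmk:d3}.
\end{proof}

\section{construction of an approximate solution}\label{sec:construction}

In this section we prove

\begin{proposition}\label{prop:approx}
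For $|x|\le Z_0\tau$ and small $\tau$ there exist real radial functions $\theta(t,x)$ and
$w(\vartheta;t,x)$, the latter periodic in $\vartheta$, such that
\beq\label{approx.size}
\theta-\theta_0\in\tau^{b/2}\calB,\qquad w\in\tau^{2b}\calB ,
\eeq
and such that the following holds. If $\omega=\langle\pp\theta,\pp\theta\rangle^{1/2}$ and
\beq\label{ua.def}
\ua(t,x):=\omega^\sigma\big(U(\theta)+w(\theta;t,x)\big),
\eeq
then $\Box\ua+(\ua)^p$ is flat.
\end{proposition}

It follows from \eqref{approx.size} that, for small $\tau$,
\beq\label{symbols}
\log(\tau^b\theta),\ \ \log(\tau^\beta\theta_t),\ \ \log(\tau^\beta\omega)\ \in\calB,
\qquad\qquad \frac{\theta_r}{\theta_t}-v\in\tau^b\calB .
\eeq
In particular, each derivative of $\ua$ is bounded by a power of $\tau^{-1}$.

\subsection{Some preliminaries}

Since $\sigma p=\sigma+2$, the chain rule shows that any function of the form \eqref{ua.def}
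satisfies
\[
\Box\ua+(\ua)^p=\omega^{\sigma+2}\,S[\theta,w]\big|_{\vartheta=\theta},
\]
where
\beq\label{S.def}
\begin{aligned}
S[\theta,w]:={}&Hw+J[\theta]\,U'+\big((U+w)^p-U^p-pU^{p-1}w\big)\\
&+J[\theta]\,w'+2\omega^{-2}\langle\pp\theta,\pp w'\rangle
+\omega^{-\sigma-2}\,\Box\big(\omega^\sigma(U+w)\big)
\end{aligned}
\eeq
and
\[
J[\theta]:=\omega^{-2\sigma-2}\dive(\omega^{2\sigma}\pp\theta).
\]
In \eqref{S.def}, the variables $\vartheta$ and $(t,x)$ are independent. Primes and $H$ act on
the first, and $\pp$ and $\Box$ on the second. By Lemma \ref{lem:phase}, $J[\theta_0]=0$.
The linearization of $J$ at $\theta_0$ is
\beq\label{Jprime}
J'f=\omega_0^{-2\sigma-2}\Big(\dive(\omega_0^{2\sigma}\pp f)
+2\sigma\dive\big(\omega_0^{2\sigma-2}\langle\pp\theta_0,\pp f\rangle\pp\theta_0\big)\Big).
\eeq

For $j\in\Z$, let $\calH^j$ be the space of finite sums of real functions $\tau^{jb}s^lF(Z)$,
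where $l\ge0$ is an integer and $F$ is smooth and even on $[-Z_0,Z_0]$. We write
$\calH^j_{per}$ when $F$ may also depend, smoothly and periodically, on $\vartheta$. Elements of
these spaces are said to have \emph{order} $j$. Thus $\theta_0$ has order $-1$, and $J'$ raises
the order by $2$.

\begin{lemma}\label{lem:acoustic}
For every $j$, the map $J':\calH^{j}\to\calH^{j+2}$ is onto.
\end{lemma}

The same linear problem is solved in \cite{SWZ2}. We give a proof in Appendix
\ref{appendix}.

\subsection{Proof of Proposition \ref{prop:approx}}

We first find formal series
\beq\label{series}
\theta=\theta_0+\sum_{j\ge1}\theta_j,\qquad w=\sum_{j\ge2}w_j,\qquad
\theta_j\in\calH^j,\quad w_j\in\calH^j_{per},
\eeq
such that $S[\theta,w]=0$. We write $O_j$ for a formal series whose terms have order at least
$j$. For any series \eqref{series} we have $\omega=\omega_0(1+O_2)$ and $J[\theta]=O_3$. The
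operator $\omega^{-2}\langle\pp\theta,\pp\,\cdot\,\rangle$ raises the order by $1$, and
$\omega^{-\sigma-2}\Box(\omega^\sigma\,\cdot\,)$ raises it by $2$. So $S[\theta,w]=O_2$ is a
well-defined formal series, and \eqref{S.def} shows that
\beq\label{change.w}
S[\theta,w+\tilde w]=S[\theta,w]+H\tilde w+O_{j+1}\qquad\mbox{if }\tilde w\in\calH^j_{per},\ j\ge2 .
\eeq
Now let $\tilde\theta\in\calH^{j-2}$ with $j\ge3$. Adding $\tilde\theta$ to $\theta$ changes
$\pp\theta$ and $\omega$ by terms of relative order $j-1\ge2$. It therefore changes $J[\theta]$
by $J'\tilde\theta+O_{j+2}$, and it changes the second line of \eqref{S.def} by $O_{j+1}$. Thus
\beq\label{change.theta}
S[\theta+\tilde\theta,w]=S[\theta,w]+(J'\tilde\theta)\,U'+O_{j+1}
\qquad\mbox{if }\tilde\theta\in\calH^{j-2},\ j\ge3 .
\eeq

To start, $S[\theta_0,0]=\omega_0^{-\sigma-2}(\Box\omega_0^\sigma)\,U$ has order $2$, contains no
power of $s$, and is orthogonal to $U'$. Lemma \ref{lem:fredholm} yields $w_2\in\calH^2_{per}$,
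again with no power of $s$, such that $S[\theta_0,w_2]=O_3$.

Suppose that $j\ge3$ and that we have found finite sums $\theta,w$ with
$S[\theta,w]=g+O_{j+1}$ and $g\in\calH^j_{per}$. By Lemma \ref{lem:fredholm} there are
$w_j\in\calH^j_{per}$ and $a\in\calH^j$ such that $Hw_j+aU'=-g$. By Lemma \ref{lem:acoustic}
there is $\theta_{j-2}\in\calH^{j-2}$ such that $J'\theta_{j-2}=a$. Then \eqref{change.w} and
\eqref{change.theta} give $S[\theta+\theta_{j-2},w+w_j]=O_{j+1}$. This completes the induction.

We now sum the series as in Borel's lemma, multiplying the $j$th terms by $\chi(\tau/\delta_j)$,
where $\chi\in C^\infty_c(\R)$ equals $1$ near $0$ and $\delta_j\to0$ sufficiently fast. We obtain
smooth functions, still called $\theta$ and $w$, whose difference from the partial sums up to
order $j$ lies in $\tau^{(j+1/2)b}\calB$ for every $j$. Since $S$ is a smooth expression in
finitely many derivatives of its arguments, $S[\theta,w]$ belongs to $\tau^j\calB$ for every $j$.
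The substitution $\vartheta=\theta(t,x)$ costs only a power of $\tau$ for each derivative, so
$\Box\ua+(\ua)^p$ is flat. Finally, \eqref{approx.size} holds because $\theta_1$ has order $1$ and
$w_2$ contains no power of $s$. \qed

\section{the linearized operator in comoving coordinates}\label{sec:comoving}

From now on $\theta,\omega$ and $\ua$ are fixed as in Proposition \ref{prop:approx}, and
$L=\Box+p(\ua)^{p-1}$. We take $\theta$ as a time coordinate, and we label the curves orthogonal
to its level sets by a radial coordinate $\rho$. We set
\[
\gamma:=1-v'(0),
\]
which is positive by Lemma \ref{lem:phase}.

\begin{proposition}\label{prop:comoving}
For $|r|\le Z_0\tau$ and small $\tau$ there exist smooth functions $\rho,\alpha,k,q_1$, with
$\rho$ odd in $r$ and the others even, such that $(t,r)\mapsto(\theta,\rho)$ is a diffeomorphism
onto its image and the following hold.

{\bf 1}. We have $\alpha>0$ and
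\beq\label{measure}
\rho^{d-1}\,d\rho\,d\theta=\alpha^2\omega^2\,r^{d-1}\,dr\,dt .
\eeq

{\bf 2}. For radial $\phi$ we have $L(\alpha\phi)=\alpha\omega^2(\calL\phi+q_1\phi)$, where
\beq\label{calL.def}
\calL\phi:=\phi_{\theta\theta}+pU^{p-1}(\theta)\phi-\rho^{1-d}\big(\rho^{d-1}k\,\phi_\rho\big)_\rho .
\eeq

{\bf 3}. For $Z\ge0$,
\beq\label{coeff.est}
\rho\approx Z\tau^\gamma,\qquad \sqrt k\approx\frac{\tau^\gamma}{\theta},\qquad
|k_\theta|\le\frac{Ck}\theta,\qquad|\rho k_\rho|\le CZk,\qquad|q_1|\le\frac C{\theta^2}.
\eeq
\end{proposition}

\begin{proof}
{\bf Step 1: definition of $\rho$}. The equation $\langle\pp\theta,\pp\rho\rangle=0$ can be written
\beq\label{transport}
(\pp_s+B\pp_Z)\rho=0,\qquad B:=Z-\theta_r/\theta_t .
\eeq
The function $B$ is odd in $Z$. By \eqref{symbols} and Lemma \ref{lem:phase}, there is $s_0$ such
that $B\ge c_0Z$ for $s\ge s_0$ and $0\le Z\le Z_0$. So the backward characteristic through a
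point $(s,Z)$ satisfies
\beq\label{backward}
|Z(s')|\le Z_0e^{-c_0(s-s')}\qquad\mbox{for }s_0\le s'\le s .
\eeq
We can therefore solve \eqref{transport} for $s\ge s_0$ with $\rho(s_0,Z)=Z$. The solution is smooth
and odd, and $\rho_Z>0$. Two points with the same value of $\rho$ lie on the same characteristic,
and $\theta$ is strictly increasing along characteristics. Thus $(\theta,\rho)$ is injective.

The function $\zeta:=\log(e^{\gamma s}\rho_Z)$ solves
\[
(\pp_s+B\pp_Z)\zeta=\gamma-B_Z=O(|Z|+e^{-bs}).
\]
By \eqref{backward}, the integral of $|\gamma-B_Z|$ along any characteristic is at most $C$. Hence
$\zeta$ is bounded, and $\int_{s'}^sB_Z\ge\gamma(s-s')-C$ along characteristics. If the
$Z$-derivatives of $\zeta$ of order less than $j$ are bounded, then so is
$(\pp_s+B\pp_Z+jB_Z)\pp_Z^j\zeta$, and integration along characteristics bounds $\pp_Z^j\zeta$.
Derivatives in $s$ are then bounded by the equation. So $\zeta\in\calB$. Since
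$\rho(s,Z)=Z\int_0^1\rho_Z(s,yZ)\,dy$, we conclude that
\beq\label{rho.symbol}
\log(\tau^{1-\gamma}\rho_r),\ \ \log(\tau^{1-\gamma}\rho/r)\ \in\calB .
\eeq

{\bf Step 2: the change of variables}. Since $\rho_t=\rho_r\theta_r/\theta_t$, the Jacobian is
$\theta_t\rho_r-\theta_r\rho_t=\rho_r\omega^2/\theta_t>0$. We define
\[
\alpha^2:=\Big(\frac\rho r\Big)^{d-1}\frac{\rho_r}{\theta_t},\qquad
k:=\frac{\rho_r^2}{\theta_t^2}=-\frac{\langle\pp\rho,\pp\rho\rangle}{\omega^2}.
\]
Then \eqref{measure} holds, and for radial $f,g$,
\[
\alpha^2\langle\pp f,\pp g\rangle\,r^{d-1}dr\,dt=(f_\theta g_\theta-kf_\rho g_\rho)\,\rho^{d-1}d\rho\,d\theta .
\]
Integrating by parts on both sides, we find that
\[
\alpha^{-2}\omega^{-2}\dive(\alpha^2\pp\phi)=\phi_{\theta\theta}-\rho^{1-d}(\rho^{d-1}k\phi_\rho)_\rho .
\]
Since $\alpha\Box(\alpha\phi)=\dive(\alpha^2\pp\phi)+(\alpha\Box\alpha)\phi$ and $\sigma(p-1)=2$,
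conclusion {\bf 2} holds with
\[
q_1=\frac{\Box\alpha}{\alpha\omega^2}+p\big((U+w)^{p-1}-U^{p-1}\big)\Big|_{\vartheta=\theta}.
\]

{\bf Step 3: estimates}. The first two estimates in \eqref{coeff.est} follow from \eqref{symbols} and
\eqref{rho.symbol}. These also show that each of $\alpha$ and $k$ is a power of $\tau$ times the
exponential of an even element of $\calB$. Hence $|\Box\alpha|\le C\tau^{-2}\alpha$, and with
\eqref{approx.size} this gives $|q_1|\le C\tau^{2b}\le C\theta^{-2}$. Finally,
\[
\pp_\theta=\frac{\theta_t\pp_t-\theta_r\pp_r}{\omega^2},\qquad
\rho\,\pp_\rho=\frac{\rho\,\theta_t}{\rho_r\omega^2}(\theta_t\pp_r-\theta_r\pp_t).
\]
In terms of $\pp_s$ and $\pp_Z$, these vector fields have coefficients of size $O(1/\theta)$ and $O(Z)$
respectively. This gives the bounds on the derivatives of $k$.
\end{proof}

\section{linear estimates}\label{sec:linests}

We will work with weights that vanish faster than any power of $\tau$, but only slightly faster. This
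is what will make the final solution $C^\infty$. Given $\Lambda_0\ge2$, we call a function
$\Lambda:[0,\infty)\to\R$ \emph{admissible} if it is continuous, nondecreasing and unbounded, and
\[
\Lambda_0\le\Lambda(y)\le\Lambda_0+\sqrt y .
\]
For such a function and for $0<\rho,\tau\le1$ we define
\beq\label{N.def}
N(\rho):=\exp\Big(-\int_0^{\log(1/\rho)}\Lambda(y)\,dy\Big),\qquad
\varpi(\tau):=\big(\tau^bN(\tau^\gamma)\big)^{1/2},
\eeq
with $N(0):=0$. Since $\Lambda$ increases to infinity,
\beq\label{varpi.flat}
\mbox{for every $a\in\R$, \ $\tau^{-a}\varpi(\tau)$ is increasing near $0$ and tends to $0$ as $\tau\to0$.}
\eeq

We fix $1<Z_*<Z_1<Z_2<Z_0$ and smooth even cutoff functions $\chi_1(Z),\chi_2(Z)$, where $\chi_i=1$
for $|Z|\le Z_i$, the support of $\chi_1$ lies in $\{|Z|<Z_2\}$, and that of $\chi_2$ lies in
$\{|Z|<Z_0\}$. We set
\[
\bar u:=\chi_2\ua,\qquad q:=p\bar u^{p-1}.
\]
These are defined for all $x\in\R^d$, and $L=\Box+q$ for $Z\le Z_2$.

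Given $\tau_0>0$, $j\in\Z$ and $a\in\R$, let $X^j_a$ be the space of real radial distributions on
$(0,\tau_0)\times\R^d$ with norm
\[
\|f\|_{X^j_a}:=\big\|\tau^a\varpi^{-1}f\big\|_{L^2((0,\tau_0);H^j(\R^d))}.
\]
We regard $\tau$ as the time variable, and we define
\[
\calE f(\tau):=\int_0^\tau\frac{\sin((\tau-\tau')|\nabla|)}{|\nabla|}f(\tau')\,d\tau',\qquad
\calE_1f:=\pp_\tau\calE f .
\]
Then $\Box\calE f=f$ and $\Box\calE_1f=\pp_\tau f$. By \eqref{varpi.flat} and the Cauchy--Schwarz
inequality,
\beq\label{free}
\|\calE f(\tau)\|_{H^{j+1}}+\|\calE_1f(\tau)\|_{H^j}\le C\tau^{-a}\varpi(\tau)\|f\|_{X^j_a},
\eeq
and $\calE f$, $\calE_1f$ are continuous in $\tau$ with values in these spaces. In particular,
$\calE:X^j_a\to X^{j+1}_a$ and $\calE_1:X^j_a\to X^j_a$ are bounded.

The goal of this section is to prove

\begin{theorem}\label{thm:linear}
There exists $\Lambda_0$ such that for every admissible $\Lambda$ there are $\tau_0>0$ and linear
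operators $\calG,\calY$ on $X^0_0$ with the following properties. For every $f\in X^0_0$,
\beq\label{G.eqn}
\calG f=\calE(f-q\,\calG f)+\calY f,\qquad\qquad\Box\calY f=0\ \mbox{ in }\calC(Z_*,\tau_0),
\eeq
and hence $L\calG f=f$ in $\calC(Z_*,\tau_0)$. For every $j\ge0$, the function $\calY f$ is continuous
in $\tau$ with values in $H^j$, and there are constants $a,C$ depending on $j$ such that
\beq\label{G.est}
\|\calY f(\tau)\|_{H^j}\le C\tau^{-a}\varpi(\tau)\|f\|_{X^0_0},\qquad
\|\calG f(\tau)\|_{H^j}\le C\tau^{-a}\varpi(\tau)\|f\|_{X^j_0}.
\eeq
\end{theorem}

The theorem is a consequence of the following estimate, which is the heart of the paper and is proved
in Sections \ref{sec:weights} and \ref{sec:multiplier}.

\begin{proposition}\label{prop:apriori}
There exists $\Lambda_0$ such that for every admissible $\Lambda$ there are $\tau_0,C>0$ for which
\beq\label{apriori}
\|\varpi\Phi\|_{L^2}\le C\|\tau^{-b}\varpi L\Phi\|_{L^2}
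\qquad\mbox{for all radial }\Phi\in C^\infty_c(\calC(Z_0,\tau_0)).
\eeq
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
{\bf Step 1: a weak solution}. Let $f\in X^0_0$. By \eqref{apriori}, the linear functional
$\tau^{-b}\varpi L\Phi\mapsto\int f\Phi$ is well defined on a subspace of the radial functions in
$L^2(\calC(Z_0,\tau_0))$, with norm at most $C\|f\|_{X^0_0}$. We represent it by an element of the
closure of that subspace, which we write as $\tau^b\varpi^{-1}g$. Then $g$ is radial, depends linearly
on $f$, and satisfies
\[
Lg=f\ \mbox{ in }\calC(Z_0,\tau_0),\qquad\|\tau^b\varpi^{-1}g\|_{L^2}\le C\|f\|_{X^0_0}.
\]
Here we have used that $L$ is symmetric, and that it is enough to test a radial distribution against
radial functions. It follows that on all of $(0,\tau_0)\times\R^d$,
\[
(\Box+q)(\chi_1g)=f+h_0+\pp_\tau h_1,
\]
where
\[
h_0:=(\chi_1-1)f-2\nabla\cdot(g\nabla\chi_1)-g\,\Box\chi_1,\qquad h_1:=2g\,\pp_\tau\chi_1 .
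\]
Both $h_i$ are supported in $\{Z\ge Z_1\}$, and $\|h_i\|_{X^{-1}_{b+2}}\le C\|f\|_{X^0_0}$. Writing
$K:=-\calE\circ q$, we claim that
\beq\label{duhamel}
(1-K)(\chi_1g)=\calE f+\calE h_0+\calE_1h_1 .
\eeq
Indeed, the difference of the two sides is a free wave that belongs to some $X^{-1}_a$. For almost every
frequency, its Fourier transform in $x$ solves a second-order ODE in $\tau$ with constant coefficients,
and is square integrable against $\tau^{-4}d\tau$. It therefore vanishes.

{\bf Step 2: smoothing the exterior source}. Fix $a_0\ge0$ with $\|q(\tau)\|_{C^2}\le C\tau^{-a_0}$, and
let $M:=b+2+3a_0$. For $0<\delta<Z_1-Z_*$, let $\Gamma$ denote convolution in $x$ with a radial mollifier
supported in the ball of radius $\delta\tau^M$. We define
\[
Yf:=\calE\Gamma h_0+\calE_1\Gamma h_1,\qquad z:=\calE(1-\Gamma)h_0+\calE_1(1-\Gamma)h_1 .
\]
The functions $\Gamma h_i$ vanish for $Z<Z_*$, and for every $j$ they belong to some $X^j_a$. By
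\eqref{free}, $Y$ has all the properties asserted for $\calY$.

Since $\|(1-\Gamma)h\|_{H^{-2}}\le C\delta\tau^M\|h\|_{H^{-1}}$, we have
$\|z\|_{X^{-2}_{-3a_0}}\le C\delta\|f\|_{X^0_0}$. For $|j|\le2$, multiplication by $q$ maps $X^j_a$ to
$X^j_{a+a_0}$, and so $K$ maps $X^j_a$ to $X^{j+1}_{a+a_0}$. Thus
\[
Rf:=qK^2z\qquad\mbox{satisfies}\qquad\|Rf\|_{X^0_0}\le C\delta\|f\|_{X^0_0},
\]
with $C$ independent of $\delta$. We fix $\delta$ so that $C\delta\le\frac12$. By \eqref{duhamel}, the
function $Gf:=\chi_1g-z-Kz-K^2z$ satisfies
\[
(1-K)Gf=\calE f+Yf+K^3z=\calE(f-Rf)+Yf .
\]
So \eqref{G.eqn} holds for $\calG:=G(1-R)^{-1}$ and $\calY:=Y(1-R)^{-1}$.

{\bf Step 3: regularity}. By construction, $\calG$ is bounded from $X^0_0$ to some $X^{-2}_a$. Each
derivative of $q$ is bounded by a power of $\tau^{-1}$. So each substitution of an estimate for $\calG f$
into the right-hand side of \eqref{G.eqn} gains one derivative and loses a power of $\tau$, by
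\eqref{free}, as long as the regularity of $f$ permits. After $j+2$ substitutions we obtain the second
estimate in \eqref{G.est}.
\end{proof}

\subsection{The weights}\label{sec:weights}

In the rest of this section we work in $\calC(Z_0,\tau_0)$, in the coordinates $(\theta,\rho)$ with
$\rho\ge0$. Constants are independent of $\Lambda_0$ and $\Lambda$, provided that $\tau_0$ is small enough
depending on $\Lambda_0$. We write $o(1)$ for a quantity that tends to zero uniformly as $\tau_0\to0$, with
$\Lambda_0$ fixed. We set $\lambda:=\sqrt{\log\theta}$, and we assume that $\lambda\ge\Lambda_0$.

Our main weight is $N(\rho)$. It is of class $C^1$, and \eqref{N.def} implies that
\beq\label{N.ratio}
\Big(\frac{\rho_1}{\rho_2}\Big)^{\Lambda_0+\sqrt{\log(1/\rho_1)}}\le\frac{N(\rho_1)}{N(\rho_2)}
\le\Big(\frac{\rho_1}{\rho_2}\Big)^{\Lambda_0}\qquad\mbox{for }0<\rho_1\le\rho_2\le1 .
\eeq
Because $N$ vanishes on the axis, we add to it a small function of $\theta$. Let
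\[
I(\theta):=\int_0^\theta(U')^2,\qquad\bar\rho(\theta):=C_1I^{-\gamma/b},\qquad
\eta(\theta):=I^{-1/2}N(\bar\rho).
\]
Since $I\approx\theta\approx\tau^{-b}$, we can fix $C_1$ so that $\rho\le\bar\rho$ and
$\tau^\gamma\le\bar\rho$ throughout the cone. Then by \eqref{coeff.est},
\beq\label{sizes}
\bar\rho\approx\tau^\gamma,\qquad\rho/\bar\rho\approx Z,\qquad\sqrt k\approx\bar\rho/\theta,\qquad
\rho/\sqrt k\approx Z\theta .
\eeq
We have used $I$ rather than $\theta$ in order that $\eta'$ be divisible by the zero mode. Indeed,
differentiation gives
\beq\label{eta.prime}
\eta'=U'(\theta)\,\teta(\theta)\qquad\mbox{with}\qquad|\teta|\le C\lambda\eta/\theta .
\eeq
Finally, we define
\[
m:=N+\eta,\qquad\Psi(\rho):=\rho^{1-d}\int_0^\rho N(y)y^{d-1}dy,\qquad\psi:=\Psi+\eta\rho .
\]
From the definition and \eqref{N.ratio},
\beq\label{psi.props}
\rho^{1-d}(\rho^{d-1}\psi)_\rho=N+d\,\eta,\qquad\psi_\rho=m-(d-1)\frac\Psi\rho,\qquad
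0\le\frac\Psi\rho\le\frac N{\Lambda_0}.
\eeq

The next lemma says that each of the two parts of $m$ absorbs the errors created by the other.

\begin{lemma}\label{lem:weights}
We have
\beq\label{absorb}
\lambda Z\eta+\sqrt k\,N'=o(1)\,m
\eeq
and
\beq\label{m.varpi}
C^{-1}\varpi^2\le m\le C\tau^{-2b}\varpi^2 .
\eeq
\end{lemma}

\begin{proof}
If $Z\le\lambda^{-2}$, then $\lambda Z\eta\le m/\lambda$. If $Z\ge\lambda^{-2}$, then
$\log(1/\rho)\le C\lambda^2$, and \eqref{N.ratio} gives
\[
N(\rho)/N(\bar\rho)\ge(C\lambda^2)^{-C\lambda}\ge e^{-\lambda^2/4}=\theta^{-1/4}
\]
for small $\tau_0$. So in this case $\lambda Z\eta\le C\lambda\theta^{-1/4}N$.

Next, $\rho N'=\Lambda(\log\frac1\rho)N\le\big(C\lambda+\sqrt{\log(\bar\rho/\rho)}\,\big)N$. Using
\eqref{sizes}, \eqref{N.ratio} and $\Lambda_0\ge2$, we obtain
\[
\sqrt k\,N'\le\frac C\theta\Big(\lambda+\sqrt{\log(\bar\rho/\rho)}\Big)\frac\rho{\bar\rho}\,N(\bar\rho)
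\le\frac{C\lambda}\theta N(\bar\rho)\le C\lambda\theta^{-1/2}\eta .
\]
This proves \eqref{absorb}. Finally, $C^{-1}\theta^{-1/2}N(\bar\rho)\le m\le CN(\bar\rho)$, while
\eqref{N.ratio} gives $1\le N(\bar\rho)/N(\tau^\gamma)\le e^{C\lambda}\le\theta$. These imply
\eqref{m.varpi}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}\label{sec:multiplier}

We may assume that $\Phi$ is real. We write $\Phi=\alpha\phi$ and extend $\phi$ by zero to a smooth,
compactly supported function of $\theta\in\R$ and $\rho\ge0$. As in Lemma \ref{lem:identity}, we set
\[
c:=U'\phi-\nu U\phi_\theta,\qquad E:=U'\phi_\theta-U''\phi ,
\]
where $U$ and its derivatives are evaluated at $\theta$. The quantity that we will control is
\[
\en:=E^2+k\phi_\rho^2+k\phi^2/\rho^2 .
\]
By \eqref{sizes},
\beq\label{phi.by.e}
|\phi|+|\rho\phi_\rho|\le CZ\theta\,\en^{1/2}.
\eeq
Unless otherwise indicated, integrals are taken with respect to $\rho^{d-1}d\rho\,d\theta$. Because of the
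factor $\rho^{d-1}$, no boundary terms will arise at $\rho=0$.

{\bf Step 1: the radial multiplier}. Let $X:=2\psi\pp_\rho+N+d\,\eta$. By \eqref{psi.props}, for every fixed
$\theta$ the operator $X$ is antisymmetric with respect to $\rho^{d-1}d\rho$. Hence
\[
\int pU^{p-1}\phi\,X\phi=0,\qquad
\int\phi_{\theta\theta}\,X\phi=-\int\eta'\phi_\theta\,(2\rho\phi_\rho+d\,\phi).
\]
On the zero mode, $\phi_\theta$ is as large as $\phi$, so a direct estimate of the last integral would lose
a factor of $\theta$. However, \eqref{eta.prime} and \eqref{id1} give $\eta'\phi_\theta=\teta(E+U''\phi)$,
and $\teta U''\phi\,(2\rho\phi_\rho+d\,\phi)\rho^{d-1}=(\teta U''\rho^d\phi^2)_\rho$ integrates to zero.
So $\eta'\phi_\theta$ may be replaced by $\teta E$.

For the last term of $\calL$, two integrations by parts give
\[
\int k\phi_\rho\,(X\phi)_\rho=\int(2k\psi_\rho-\psi k_\rho)\phi_\rho^2+\int kN'\phi\,\phi_\rho .
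\]
Altogether,
\beq\label{morawetz}
\int(2k\psi_\rho-\psi k_\rho)\phi_\rho^2+\int kN'\phi\,\phi_\rho
=\int\calL\phi\;X\phi+\int\teta E\,(2\rho\phi_\rho+d\,\phi).
\eeq

{\bf Step 2: the zero mode}. We multiply \eqref{id2} by $m$ and integrate, using
$H\phi=\calL\phi+\rho^{1-d}(\rho^{d-1}k\phi_\rho)_\rho$. This yields
\beq\label{zero1}
-\int\eta'cE=(1-\nu)\int mE^2+\int m(\phi-2\nu UE)\calL\phi
-\int k\phi_\rho\big(m(\phi-2\nu UE)\big)_\rho .
\eeq
On the left, $\eta'c=\teta(\phi-\nu UE)$ by \eqref{id1}. On the right,
\[
k\phi_\rho\big(m(\phi-2\nu UE)\big)_\rho
=mk\phi_\rho^2+kN'\phi\,\phi_\rho-2\nu UkN'E\phi_\rho-2\nu Umk\phi_\rho E_\rho .
\]
Since $2\phi_\rho E_\rho=U'(\phi_\rho^2)_\theta-2U''\phi_\rho^2$, an integration by parts in $\theta$ shows
that
\[
-\int2\nu Umk\phi_\rho E_\rho
=\int\nu\big((U')^2+3UU''\big)mk\phi_\rho^2+\int\nu UU'(mk)_\theta\,\phi_\rho^2 .
\]
We are thus led to the periodic function
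\beq\label{kappa}
\kappa:=1+\nu\big((U')^2-3U^{p+1}\big),\qquad\mbox{which satisfies }\ \kappa\le1+\nu
\eeq
by \eqref{U.energy}. With this notation, \eqref{zero1} becomes
\beq\label{zero2}
\begin{aligned}
&\int m\big((1-\nu)E^2-\kappa k\phi_\rho^2\big)-\int kN'\phi\,\phi_\rho\\
&\qquad=-\int m(\phi-2\nu UE)\calL\phi-\int\teta E(\phi-\nu UE)\\
&\qquad\qquad-\int2\nu UkN'E\phi_\rho+\int\nu UU'(mk)_\theta\,\phi_\rho^2 .
\end{aligned}
\eeq

{\bf Step 3: positivity}. We add \eqref{morawetz} and \eqref{zero2}. The terms $kN'\phi\,\phi_\rho$ cancel,
and we obtain
\beq\label{main.id}
\begin{aligned}
&\int\Big(2\psi_\rho-\frac{\psi k_\rho}k-\kappa m\Big)k\phi_\rho^2+(1-\nu)\int mE^2\\
&\qquad=\int\calL\phi\;\calM\phi+\int\teta E\big(2\rho\phi_\rho+(d-1)\phi+\nu UE\big)\\
&\qquad\qquad-\int2\nu UkN'E\phi_\rho+\int\nu UU'(mk)_\theta\,\phi_\rho^2 ,
\end{aligned}
\eeq
where
\[
\calM\phi:=2\psi\phi_\rho+(d-1)\eta\phi+2\nu mUE .
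\]
By \eqref{psi.props}, \eqref{coeff.est}, \eqref{kappa} and \eqref{absorb},
\[
2\psi_\rho-\frac{\psi k_\rho}k-\kappa m\ \ge\ (1-\nu)m-\frac{CN}{\Lambda_0}-CZ\eta
\ \ge\ \Big(1-\nu-\frac C{\Lambda_0}-o(1)\Big)m .
\]
Note that $1-\nu\ge\frac12$.

The remaining part of $\en$ is controlled by Hardy's inequality. For fixed $\theta$, since $m_\rho\ge0$,
\[
(d-2)\int_0^\infty m\phi^2\rho^{d-3}d\rho\le\int_0^\infty(m\rho^{d-2})_\rho\,\phi^2\,d\rho
=-2\int_0^\infty m\phi\,\phi_\rho\,\rho^{d-2}d\rho .
\]
We apply the Cauchy--Schwarz inequality, recalling that $d\ge3$ and that $k$ is comparable to a function of
$\theta$. This gives $\int mk\phi^2/\rho^2\le C\int mk\phi_\rho^2$. Consequently there is $c_1>0$ such that
the left-hand side of \eqref{main.id} is at least
\beq\label{lhs}
\Big(c_1-\frac C{\Lambda_0}-o(1)\Big)\int m\,\en .
\eeq

{\bf Step 4: error terms}. By \eqref{eta.prime}, \eqref{phi.by.e} and \eqref{coeff.est}, the last three
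integrands in \eqref{main.id} are bounded respectively by
\[
C\Big(\lambda Z\eta+\frac{\lambda\eta}\theta\Big)\en,\qquad C\sqrt k\,N'\,\en,\qquad
\frac{C\lambda}\theta\,m\,\en .
\]
By \eqref{absorb}, each of these is $o(1)\,m\,\en$. Next, \eqref{psi.props} and \eqref{phi.by.e} give
\[
|\calM\phi|\le C\Big(Z\theta\big(\frac N{\Lambda_0}+\eta\big)+m\Big)\en^{1/2}\le C\theta m\,\en^{1/2}.
\]
Since $|q_1\phi|\le C\theta^{-1}\en^{1/2}$, the first of these bounds shows that
\[
|q_1\phi\;\calM\phi|\le C\Big(\frac N{\Lambda_0}+Z\eta+\frac m\theta\Big)\en
\le\Big(\frac C{\Lambda_0}+o(1)\Big)m\,\en .
\]
Combining these estimates with \eqref{main.id} and \eqref{lhs}, we find that
\[
\Big(c_1-\frac C{\Lambda_0}-o(1)\Big)\int m\,\en\le C\int\theta m\,|\calL\phi+q_1\phi|\,\en^{1/2}.
\]
We fix $\Lambda_0$ large, and then $\tau_0$ small, so that the factor on the left is at least $c_1/2$. By the
Cauchy--Schwarz inequality and \eqref{phi.by.e},
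\[
\int m\,\theta^{-2}\phi^2\le C\int m\,\en\le C\int m\,\theta^2|\calL\phi+q_1\phi|^2 .
\]
We now return to the original variables by Proposition \ref{prop:comoving}. Since $\theta/\omega\approx\tau$,
\[
\int m\,\tau^{-2}\Phi^2\,dx\,dt\le C\int m\,\tau^2|L\Phi|^2\,dx\,dt .
\]
Together with \eqref{m.varpi}, this implies \eqref{apriori}. \qed

\section{proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:mainproofs}

\begin{proof}[Proof of Theorem \ref{thm:2}]
{\bf Step 1: choice of the weight}. Fix an integer $n>d/2$, and let $\Lambda_0$ be as in Theorem
\ref{thm:linear}. By Proposition \ref{prop:approx}, the function
\[
\calR:=\chi_1\big(\Box\ua+(\ua)^p\big)
\]
is flat. So if we write $\tau^\gamma=e^{-y}$ and
$F(y):=-\log\big(\tau^{-b}\|\calR(\tau)\|_{H^n}^2\big)\in(-\infty,\infty]$, then $F(y)/y\to\infty$ as
$y\to\infty$. We choose an admissible $\Lambda$ that grows so slowly that $y\Lambda(y)\le F(y)$ for large $y$.
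Then $N(e^{-y})\ge e^{-y\Lambda(y)}\ge e^{-F(y)}$, which says that $\|\calR(\tau)\|_{H^n}\le\varpi(\tau)$ for
small $\tau$. Let $\tau_0,\calG,\calY$ be given by Theorem \ref{thm:linear} for this $\Lambda$. Then
$\calR\in X^n_0$.

{\bf Step 2: a fixed point}. Let
\[
\calQ(\tu):=(\bar u+\tu)^p-\bar u^p-q\tu=\sum_{i=2}^p\binom pi\bar u^{p-i}\tu^i .
\]
For $\tau_*\in(0,\tau_0)$ and $f$ in the closed unit ball of $X^n_0$, we define
\[
\mathcal F(f):=-\mathbf 1_{\{\tau<\tau_*\}}\big(\calR+\calQ(\calG f)\big).
\]
The space $H^n$ is an algebra, and $\|\bar u(\tau)\|_{C^n}$ is bounded by a power of $\tau^{-1}$. So by
\eqref{G.est} and \eqref{varpi.flat} there are $a,C$, independent of $\tau_*$, such that
\[
\|\calQ(\calG f_1)(\tau)-\calQ(\calG f_2)(\tau)\|_{H^n}\le C\tau^{-a}\varpi(\tau)^2\|f_1-f_2\|_{X^n_0}
\]
for $f_1,f_2$ in the unit ball. Hence the Lipschitz constant of $\mathcal F$ is at most
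$C\|\tau^{-a}\varpi\|_{L^2(0,\tau_*)}$. Both this number and $\|\mathcal F(0)\|_{X^n_0}$ tend to zero with
$\tau_*$. We fix $\tau_*$ so that both are at most $\frac12$. Then $\mathcal F$ is a contraction of the unit
ball into itself. Let $f$ be its fixed point, and set $\tu:=\calG f$.

{\bf Step 3: smoothness}. Since $\calE g(\tau)$ depends only on the restriction of $g$ to $(0,\tau)$, it follows
from \eqref{G.eqn} that
\beq\label{final.eqn}
\tu=-\calE\big(\calR+(\bar u+\tu)^p-\bar u^p\big)+\calY f\qquad\mbox{for }0<\tau<\tau_* .
\eeq
Suppose that $j\ge n$ and that $\|\tu(\tau)\|_{H^j}=O(\tau^i)$ on $(0,\tau_*)$ for every $i$. This is true for
$j=n$ by \eqref{G.est}. Then the same holds for the argument of $\calE$ in \eqref{final.eqn}. Since $\calE$
gains a derivative, \eqref{final.eqn} and \eqref{G.est} show that it holds for $\tu$ with $j+1$ in place of $j$.
Thus $\tu$ is continuous in $\tau$ with values in every $H^j$, and its norms vanish faster than any power of
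$\tau$.

In $\calC(Z_*,\tau_*)$ we have $\chi_1=\chi_2=1$ and $\Box\calY f=0$. So \eqref{final.eqn} shows that
$u:=\ua+\tu$ solves \eqref{NLW} there in the sense of distributions. All spatial derivatives of $u$ are
continuous, and the equation $\pp_t^2u=\Delta u-u^p$ then implies that $u$ is smooth. It is real and radial by
construction. Finally, \eqref{t2.estimate} follows from \eqref{approx.size}, \eqref{ua.def} and the decay of
$\tu$, and at $x=0$ we have $\theta_0=\tau^{-b}/b$ and $\omega_0=\tau^{-\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Theorem A, there is $d'\in\{4,5\}$ with $d'\le d$ such that $(d',p)$ admits an imploding profile. We regard
the solution given by Theorem \ref{thm:2} in dimension $d'$ as a function $u^*$ of $(t,x)\in\R^{1+d}$ that does
not depend on the last $d-d'$ variables. It is a smooth solution of \eqref{NLW} in the set
$\{-\tau_*<t<0,\ |x|<Z_*|t|\}\subset\R^{1+d}$.

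Fix $\tau_1\in(0,\tau_*)$. Since $Z_*>1$, there exist real $u_0,u_1\in C^\infty_c(\R^d)$ that agree with
$u^*(-\tau_1,\cdot)$ and $\pp_tu^*(-\tau_1,\cdot)$ on $\{|x|\le\tau_1\}$. Let $u$ be the smooth solution with these
data, and let $[0,T)$ be its maximal interval of existence. By uniqueness in light cones,
\[
u(t,0)=u^*(t-\tau_1,0)\qquad\mbox{for }0\le t<\min\{T,\tau_1\}.
\]
The right-hand side is unbounded as $t\nearrow\tau_1$, so $T\le\tau_1$. If $u$ were bounded on
$[0,T)\times\R^d$, then energy estimates would bound all its Sobolev norms, and it would extend beyond $T$.
Hence $\limsup_{t\nearrow T}\|u(t)\|_{L^\infty}=\infty$.
\end{proof}

\appendix

\section{The linearized modulation equation}\label{appendix}

\subsection{A regular singular point}

We need the following version of the method of Frobenius.

\begin{lemma}\label{lem:fuchs}
Let $I$ be a compact interval containing $0$. Let $A_1(x,z),A_2(x,z)$ be polynomials in $z\in\C$ with
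coefficients in $C^\infty(I)$, and assume that
\[
\Sigma:=\{z:A_1(0,z)\in\{0,-1,-2,\ldots\}\}
\]
has no accumulation point. Given $F\in C^\infty(I)$, $y_0\in\C$ and $z\notin\Sigma$, the problem
\beq\label{fuchs}
xy''+A_1y'+A_2y=F,\qquad y(0)=y_0,
\eeq
has a unique solution in $C^\infty(I)$. For every $n$, this solution is a meromorphic function of $z\in\C$ with
values in $C^n(I)$.
\end{lemma}

\begin{proof}
If $\sum y_jx^j$ is the Taylor series of a solution, then \eqref{fuchs} expresses $(j+1)(j+A_1(0,z))y_{j+1}$ in
terms of $y_0,\ldots,y_j$. So all the $y_j$ are determined, and they are rational in $z$. We restrict $z$ to a
bounded set, and take $n$ so large that $n+\operatorname{Re}A_1(0,z)\ge1$ on this set. Writing
\[
y(x)=\sum_{j=0}^ny_jx^j+\int_0^x\mu^n\xi(\mu)\,d\mu ,
\]
we transform \eqref{fuchs} into
\beq\label{xi.eqn}
x\xi'+(n+A_1(0,z))\xi=F_n-x\calK\xi .
\eeq
Here $F_n$ is smooth in $x$ and rational in $z$, and
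\[
\calK\xi(x):=\frac{A_1(x,z)-A_1(0,z)}x\,\xi(x)+A_2(x,z)\int_0^1\mu^n\xi(\mu x)\,d\mu .
\]
The bounded solutions of \eqref{xi.eqn} are those of the Volterra equation
\[
\xi(x)=\int_0^1\mu^{n-1+A_1(0,z)}\big(F_n(\mu x)-\mu x\,\calK\xi(\mu x)\big)\,d\mu .
\]
The $l$th term of its Neumann series is bounded by $\|F_n\|_\infty(C|x|)^l/l!$. So there is a unique continuous
solution, and it is meromorphic in $z$. By \eqref{xi.eqn}, every $(x\pp_x)^l\xi$ is also continuous in $x$ and
meromorphic in $z$, and hence $y$ is meromorphic with values in $C^{n+1}(I)$. By uniqueness, $y$ does not depend
on $n$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:acoustic}}

By \eqref{Jprime}, the operator $\calP:=\tau^2\omega_0^2J'$ is hyperbolic, and its principal symbol is the
Lorentzian form
\[
G(\xi,\xi)=\tau^2\big(\langle\xi,\xi\rangle+2\sigma\omega_0^{-2}\langle\pp\theta_0,\xi\rangle^2\big).
\]
In the variables $(s,x/\tau)$ its coefficients are smooth and independent of $s$. On radial functions,
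\[
\calP=G^{ss}\pp_s^2+2G^{sZ}\pp_s\pp_Z+G^{ZZ}\pp_Z^2+g_1\pp_s+\frac{g_2}Z\pp_Z ,
\]
where $g_1,g_2$ are smooth even functions of $Z$ with $g_2(0)=-(d-1)$, and
\[
G^{ss}=1+\frac{2\sigma}{1-v^2},\qquad G^{sZ}=Z+\frac{2\sigma(Z-v)}{1-v^2},\qquad G^{ZZ}=-\frac D{1-v^2}.
\]
By Lemma \ref{lem:phase}, $G^{sZ}>0$ for $Z>0$. Also $G^{ZZ}(0)=-1$ and $G^{ZZ}(Z_0)>0$, and the only zero of
$G^{ZZ}$ in $[0,Z_0]$ is the simple zero $Z_{\rm s}$. For $z\in\C$ we define
\[
\calP_zy:=e^{zs}\calP(e^{-zs}y)=G^{ZZ}y''+\Big(\frac{g_2}Z-2zG^{sZ}\Big)y'+(z^2G^{ss}-zg_1)y .
\]

{\bf Step 1}. Let $F$ be smooth and even. We claim that $\calP_zy=F$ has a smooth even solution $y^F_z$ on
$[-Z_0,Z_0]$ that is meromorphic in $z$.

Fix $\hat Z\in(0,Z_{\rm s})$. On $[-\hat Z,\hat Z]$, multiplication by $Z/G^{ZZ}$ brings the equation into the form
\eqref{fuchs}, with $x=Z$ and $A_1(0,z)=d-1$. The solutions on this interval are even, by uniqueness. On
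$[\hat Z,Z_0]$, multiplication by $(Z-Z_{\rm s})/G^{ZZ}$ brings it into the same form with $x=Z-Z_{\rm s}$. In this case
$A_1(0,z)$ is a nonconstant affine function of $z$, because $G^{sZ}(Z_{\rm s})\ne0$.

On each of the two intervals, Lemma \ref{lem:fuchs} provides a particular solution, and a solution of the
homogeneous equation that equals $1$ at the singular point. All four are meromorphic in $z$. Let $W(z)$ be the
Wronskian at $\hat Z$ of the two homogeneous solutions. If $W\not\equiv0$, then by Cramer's rule we can add
meromorphic multiples of the homogeneous solutions so that $y$ and $y'$ match at $\hat Z$. The resulting function is
smooth, since $\hat Z$ is a regular point of the equation, and the claim follows.

Suppose that $W\equiv0$. Then for all real $z$ outside a discrete set there is a smooth even $y\ne0$ with
$\calP(e^{-zs}y)=0$. The hypersurfaces $\{s=\mbox{const}\}$ are spacelike for $\calP$, since $G^{ss}>0$. The lateral
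boundary $\{Z=Z_0\}$ is spacelike and outgoing, since $G^{ZZ}>0$ and $G^{sZ}>0$ there. So the energy inequality shows
that every smooth solution of $\calP f=0$ in $\{Z\le Z_0\}$ satisfies $\|f(s)\|_{H^1}=O(e^{C_0s})$ as $s\to\infty$,
where $C_0$ depends only on $\calP$. This is a contradiction when $z<-C_0$.

{\bf Step 2}. Given integers $j$ and $l\ge0$, and a real, smooth, even function $F$, let
\[
f:=\operatorname{Re}\ \operatorname*{Res}_{z=jb}\ \frac{(-1)^l\,l!}{(z-jb)^{l+1}}\,e^{-zs}y^F_z(Z).
\]
Then $f\in\calH^j$, and
\[
\calP f=\operatorname*{Res}_{z=jb}\ \frac{(-1)^l\,l!}{(z-jb)^{l+1}}\,e^{-zs}F=\tau^{jb}s^lF .
\]
So $\calP$ maps $\calH^j$ onto itself. Since $\tau^2\omega_0^2=\tau^{-2b}P^2(1-v^2)$, it follows that $J'$ maps
$\calH^j$ onto $\calH^{j+2}$. \qed

\end{document}
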